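\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\II}{\mathrm{II}}
\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\G{\mathcal G}
\def\e{\varepsilon}
\def\pa{\partial}

\title[The isoperimetric problem in products of hyperbolic spaces]{Weighted isoperimetric inequalities in Weyl chambers and the isoperimetric problem in products of hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a product of any number of hyperbolic spaces and a Euclidean space the isoperimetric set of each volume is unique up to isometries and strictly convex, and that it satisfies a quantitative isoperimetric inequality with the sharp exponent. The main step is a weighted isoperimetric inequality in a Weyl chamber. It shows that every symmetric space of noncompact type, of any rank, has exactly one perimeter minimizer of each volume among the sets invariant under the isotropy group.
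\end{abstract}
\maketitle

\section{Introduction}

Sharp weighted isoperimetric inequalities are mostly known when the optimal set can be guessed in advance. For a radial log-convex density it is a ball centered at the origin, by a theorem of Chambers \cite{cha}, and Fusco and La Manna \cite{FL} established the corresponding quadratic stability estimate. For a homogeneous weight in a convex cone, under a concavity assumption, it is a spherical sector \cite{CRS}, which is stable too \cite{CGPRS}.

A classical family of weights which are neither radial nor homogeneous comes from geometry. Let $X$ be a symmetric space of noncompact type and $K$ the isotropy group of a point. For $K$-invariant sets, the isoperimetric problem in $X$ is the isoperimetric problem in a Weyl chamber with weight
\[
\prod_{\alpha}\sinh^{m_\alpha}(\alpha\cdot x),
\]
where $\alpha$ runs over the positive roots. The dimension of the chamber is the rank of $X$. In rank one the optimal sets are geodesic balls, even among all competitors. This is classical for the real hyperbolic space $\HH^n$, where stability was proved in \cite{BDS}, and the other cases are settled in the recent preprint \cite{Kal}.

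In higher rank the minimizers are not balls, and the natural questions are whether they are $K$-invariant and whether they are determined by their volume. These questions go back to W.-T. Hsiang and W.-Y. Hsiang \cite{HH,Hs}. They studied products of Euclidean and hyperbolic spaces and solved the problem in $\HH^n\times\R$, with a uniqueness proof later completed in \cite{DEN}. These works rest on a reduction to an ordinary differential equation, which requires the chamber to be two-dimensional.

In this paper we remove the restriction on the dimension of the chamber. We denote by $|E|$ and $P(E)$ the Riemannian volume and perimeter of $E$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $X=\HH^{n_1}\times\dots\times\HH^{n_l}\times\R^k$, where $l\geq1$, $n_i\geq2$, $k\geq0$ and the hyperbolic factors have arbitrary negative curvatures. For every $v>0$ there is a bounded convex set $\Omega_v$, invariant under $O(n_1)\times\dots\times O(n_l)\times O(k)$, whose boundary is an analytic sphere with positive principal curvatures, such that the isoperimetric sets of volume $v$ are exactly the images of $\Omega_v$ under the isometries of $X$. Moreover, there exists $c=c(X,v)>0$ such that for every measurable set $E$ with $|E|=v$
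\begin{equation}\label{eq:main}
P(E)-P(\Omega_v)\geq c\inf_{g\in\operatorname{Isom}(X)}|E\triangle g\Omega_v|^2 .
\end{equation}
\end{thm}

The exponent $2$ is optimal. The first assertion extends to complex, quaternionic and Cayley hyperbolic factors by means of \cite{Kal}, see Remark~\ref{rem:final}.

Theorem~\ref{thm:main} is deduced from the solution of the weighted problem, which we obtain for all symmetric spaces of noncompact type.

\begin{thm}\label{thm:chamber}
Let $X=X_0\times\R^k$, where $k\geq0$ and $X_0$ is a symmetric space of noncompact type. Let $K=K_0\times O(k)$, where $K_0$ is the stabilizer of a point in the identity component of $\operatorname{Isom}(X_0)$.
\begin{itemize}
\item[(i)] For every $v>0$ exactly one set $\Omega_v$ minimizes the perimeter among $K$-invariant sets of volume $v$. It is convex, and its boundary is an analytic sphere with positive principal curvatures.
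\item[(ii)] Every bounded convex $K$-invariant open set with smooth boundary of constant mean curvature is one of the sets $\Omega_v$.
\item[(iii)] The function $I(v)=P(\Omega_v)$ is smooth, increasing and strictly concave. In particular, different sets $\Omega_v$ have different mean curvatures.
\end{itemize}
\end{thm}

We do not prove that isoperimetric sets are $K$-invariant when $X$ has an irreducible factor of higher rank. By Theorem~\ref{thm:chamber}, this is the only step missing for the uniqueness of isoperimetric sets in those spaces.

Let us describe the proof. Since no explicit candidate is available, we show that \emph{every} convex invariant set $\Omega$ with constant mean curvature $\lambda$ is a minimizer. To this end we solve the singular Dirichlet problem
\begin{equation}\label{eq:dir}
\G[t]:=-\Div\frac{\nabla t}{\sqrt{1+|\nabla t|^2}}-\frac1{t\sqrt{1+|\nabla t|^2}}=\lambda\quad\text{in }\Omega,\qquad t=0\quad\text{on }\pa\Omega .
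\end{equation}
For a Euclidean ball the graph of $t$ would be a hemisphere. The key fact is that in general $t^2+|y|^2$ is concave on a flat, so that the graph is an envelope of hemispheres. We then carry the horizontal normal of this graph to an arbitrary invariant competitor by a Brenier map. The error terms either have a sign or add up to a divergence, and this gives an isoperimetric inequality with a remainder. The remainder implies uniqueness and nondegeneracy, so that convex solutions exist for all volumes by continuation.

Several tools are borrowed. The transport step is modelled on Gromov's proof of the isoperimetric inequality, in the form used in \cite{FMP}, and the pairing of a Hessian with its inverse is akin to the one in \cite{DMSV}. The concavity of $t^2+|y|^2$ is proved by the convex envelope method of \cite{ALL}. The passage from nondegeneracy to \eqref{eq:main} is a variant of the selection principle of \cite{CL,AFM}, which is also used in \cite{FL}.

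\section{Notation and Preliminary Results}

Until Section~\ref{sec:prod}, $X$ and $K$ are as in Theorem~\ref{thm:chamber}, $n=\dim X$, and $o$ is the point fixed by $K$. Invariant means $K$-invariant, and sets are identified up to null sets. The mean curvature is the sum of the principal curvatures with respect to the outer normal $\nu$, so it is positive for balls. The letters $c,C$ denote positive constants which may change from line to line. For sets of finite perimeter we refer to \cite{maggi}.

Let $\R^d\subset X$ be the product of a maximal flat of $X_0$ through $o$ and, if $k\geq1$, of a line through the origin of $\R^k$ with direction $e_d$. We write $x'$ for the component of $x\in\R^d$ in the flat of $X_0$. The positive restricted roots $\alpha$ of $X_0$ are regarded as vectors. They span that flat and have multiplicities $m_\alpha\geq1$, and for them we set $c_\alpha(\tau)=\coth\tau$. If $k\geq1$ we add the root $\alpha=e_d$, with $m_\alpha=k-1$ and $c_\alpha(\tau)=1/\tau$. The reflections $\sigma_\alpha$ in the walls $\alpha^\perp$ generate a finite group $W$, with chamber
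\[
\Gamma=\{x\in\R^d:\ \alpha\cdot x>0\text{ for all }\alpha\}.
\]
We use the following standard consequences of the polar decomposition, see \cite{Hel,Hs}.
\begin{itemize}
\item[(a)] Every orbit of $K$ meets $\overline\Gamma$ at one point. Invariant sets and functions have $W$-invariant restrictions to $\R^d$. Along $\R^d$, gradients of invariant functions and normals to invariant hypersurfaces are tangent to $\R^d$.
\item[(b)] For invariant $E$ we have $|E|=\mu(E\cap\Gamma)$, where $d\mu=e^\omega dx$ and
\[
\nabla\omega(x)=\sum_\alpha m_\alpha c_\alpha(\alpha\cdot x)\,\alpha .
\]
The invariant extension of a vector field $\xi$ on $\Gamma$ has divergence $\Div_\omega\xi=\Div\xi+\nabla\omega\cdot\xi$.
\item[(c)] At $y\in\Gamma$, the principal curvatures of an invariant hypersurface are those of its trace on $\R^d$, together with the numbers $c_\alpha(\alpha\cdot y)\,\alpha\cdot\nu$ counted $m_\alpha$ times.
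\end{itemize}
The function $\omega$ is concave on $\Gamma$, and $\nabla\omega\cdot\xi\geq0$ for $\xi\in\overline\Gamma$. The gradient of a $W$-invariant convex function maps $\overline\Gamma$ into $\overline\Gamma$, as one sees by comparing it at $x$ and $\sigma_\alpha x$. For $p\in\overline\Gamma$ we set
\[
F_p(x)=\nabla\omega(x)\cdot(x+p)=\sum_\alpha m_\alpha c_\alpha(\alpha\cdot x)(\alpha\cdot x+\alpha\cdot p).
\]
The function $\tau c_\alpha(\tau)$ is convex on $\R$, with value $1$ at $0$, and $c_\alpha$ is convex on $(0,\infty)$. Hence $F_0$ is convex on $\R^d$, and $F_p-F_0$ is convex on
\[
\Gamma_p=\{x:\ \alpha\cdot x>0\text{ whenever }\alpha\cdot p>0\}\supset\Gamma .
\]
Since $(\tau\coth\tau)''>0$, for $y$ in a bounded subset of $\Gamma$ and all $x\in\Gamma$, $p\in\overline\Gamma$ we have
\begin{equation}\label{eq:breg}
F_p(x)\geq F_p(y)+\nabla F_p(y)\cdot(x-y)+c\min\{1,|x'-y'|^2\}.
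\end{equation}

\begin{lem}\label{lem:div}
If $E$ is bounded and invariant, and $\xi:\R^d\to\overline\Gamma$ is smooth with $|\xi|\leq1$, then $\int_{E\cap\Gamma}\Div_\omega\xi\,d\mu\leq P(E)$.
\end{lem}

\begin{proof}
Let $\eta$ be smooth and nondecreasing, with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$. Set $\chi_j=\prod_\alpha\eta(j\,\alpha\cdot x)$. The field $\chi_j\xi$ extends to a smooth invariant field of length at most $1$, and $\nabla\chi_j\cdot\xi\geq0$. Thus $\int_{E\cap\Gamma}\chi_j\Div_\omega\xi\,d\mu\leq P(E)$. Since $e^\omega\nabla\omega$ is locally bounded, we may let $j\to\infty$.
\end{proof}

\begin{defn}
A \emph{convex bubble} is a nonempty bounded invariant open set $\Omega$ with smooth boundary of constant mean curvature $\lambda$, such that $D=\Omega\cap\R^d$ is convex.
\end{defn}

By (a), $\pa D$ is smooth. It is analytic by elliptic regularity, so it contains no segment. Moreover $0\in D$ and $\lambda>0$.

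\begin{lem}\label{lem:parallel}
Let $\Omega$ be a convex bubble. There is $c_0>0$ such that, at the points of $\Omega$ outside the cut locus of $\pa\Omega$, the level sets of $s=\operatorname{dist}(\cdot,\pa\Omega)$ have mean curvature $H_s\geq\lambda+c_0s$. Moreover $|\II|^2+\Ric(\nu,\nu)\geq c_0$ on $\pa\Omega$.
\end{lem}

\begin{proof}
Follow the inner normal from $y\in\pa D\cap\Gamma$ up to the first focal point. By (c), each principal curvature $\kappa$ of the parallel hypersurfaces satisfies either $\kappa'=\kappa^2$ or $\kappa'=\kappa^2/\cosh^2(\alpha\cdot(y-s\nu))$. Since $\Omega$ is bounded, $H_s'\geq cH_s^2\geq c\lambda^2$. The other boundary points are covered by invariance and continuity. At $s=0$ we have $H_s'=|\II|^2+\Ric(\nu,\nu)$.
\end{proof}

\section{An auxiliary Dirichlet problem}

In this section $\Omega$ is a convex bubble and $R=1+\max_\Omega s+\lambda/c_0$. We shall use the following comparison principle: if $t_1,t_2>0$ and $t_1-t_2$ has a positive local maximum at a point, then $\G[t_1]>\G[t_2]$ at that point.

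\begin{prop}\label{prop:exist}
Problem \eqref{eq:dir} has an invariant solution $t\in C^\infty(\Omega)\cap C(\overline\Omega)$ with $0<t\leq\sqrt{2Rs}$ in $\Omega$.
\end{prop}

\begin{proof}
Set $b(\tau)=\sqrt{2R\tau-\tau^2}$. For $\e\in(0,1)$ let $\lambda_\e=\lambda(1-\e/R)$ and consider
\begin{equation}\label{eq:approx}
\G[t]=\ell\ \text{ in }\Omega,\qquad t=b(\e)\ \text{ on }\pa\Omega,\qquad -1/b(\e)\leq\ell\leq\lambda_\e .
\end{equation}
Where $s$ is smooth, Lemma~\ref{lem:parallel} and the choice of $R$ give
\[
\G[b(s+\e)]=\Big(1-\frac{s+\e}R\Big)H_s\geq\lambda_\e .
\]
At an interior maximum point of $t-b(s+\e)$, the function $s$ is touched from below by a smooth function. The shortest geodesic from $\pa\Omega$ then keeps minimizing beyond that point, so $s$ is smooth there. By comparison, every positive solution of \eqref{eq:approx} therefore satisfies
\[
b(\e)\leq t\leq b(s+\e).
\]
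In particular $|\nabla t|\leq b'(\e)$ on $\pa\Omega$.

To bound the gradient inside we follow \cite{Kor}. The graph of $t$ in $X\times\R$ has mean curvature $\ell+\Theta/t$, where $\Theta=(1+|\nabla t|^2)^{-1/2}$ is the vertical component of its normal $N$. Let $\nabla_g$, $\Delta_g$ be the operators of the graph and $\mathcal L=\Delta_g-t^{-1}\nabla_gt\cdot\nabla_g$. Since vertical translations are isometries,
\[
\mathcal L\Theta=-\big(|\II|^2+\Ric(N,N)+t^{-2}|\nabla_gt|^2\big)\Theta\leq C\Theta .
\]
Let $h$ be smooth and positive on $\overline\Omega$, and set $\zeta=e^{L(t-h)}-1$. At a positive interior maximum of $\zeta/\Theta$ we have $\mathcal L\zeta\leq C\zeta$. At this point $t\geq\min h$, so $|\mathcal L(t-h)|$ is bounded in terms of $h$ and $|\ell|$. For $L$ large this forces $|\nabla_g(t-h)|\leq1/2$, and hence $\Theta\geq c$. Thus
\begin{equation}\label{eq:grad}
\zeta/\Theta\leq\max\Big\{C(h,|\ell|),\ \sup_{\pa\Omega}\zeta/\Theta\Big\}.
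\end{equation}

Taking $h=b(\e)/2$ we get a $C^1$ bound for \eqref{eq:approx}, and hence a $C^{2,\beta}$ bound \cite[Chapters 6 and 13]{GT}. The linearized operator is invertible by the maximum principle, and the constant $b(\e)$ is a solution for $\ell=-1/b(\e)$. The continuity method gives a solution $t_\e$ for $\ell=\lambda_\e$. It is unique, and therefore invariant.

Let $u$ be smooth on $\overline\Omega$, positive in $\Omega$ and zero on $\pa\Omega$. After multiplying $u$ by a small constant we have $\G[u]<0$, so $t_\e\geq u$. Given a compact subset of $\Omega$, choose $h\leq u/2$ on it and $h\geq R$ on $\pa\Omega$. Then \eqref{eq:grad} bounds $|\nabla t_\e|$ on that set independently of $\e$. By interior estimates a subsequence converges to the desired solution.
\end{proof}

Given a smooth positive function $t$ on an open subset of $\R^d$, we set
\begin{equation}\label{eq:defs}
\begin{gathered}
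\psi=-\frac{t^2+|y|^2}2,\qquad p=\nabla\psi,\qquad S=D^2\psi,\qquad r=\sqrt{t^2+|y+p|^2},\\
Z=\frac{y+p}r=-\frac{\nabla t}{\sqrt{1+|\nabla t|^2}},\qquad a=\Id-Z\otimes Z .
\end{gathered}
\end{equation}
Then $\nabla r=SZ$ and $DZ=(\Id+aS)/r$. By (b), on $\Gamma$ the operator $\G$ takes the form
\begin{equation}\label{eq:flat}
\G[t]=\Div_\omega Z-\frac1r=\frac1r\Big(d-1+\tr(aS)+\nabla\omega(y)\cdot(y+p)\Big).
\end{equation}

\begin{prop}\label{prop:convex}
If $t$ is the solution given by Proposition~\ref{prop:exist}, then $\psi$ is convex on $D$.
\end{prop}

\begin{proof}
Let $\bar\psi$ be the convex envelope of $\psi$ on $\overline D$, and let $\bar t=(-2\bar\psi-|y|^2)^{1/2}\geq t$. Both functions are $W$-invariant. All points of $\pa D$ are extreme, so $\bar\psi=\psi$ on $\pa D$. Being lower semicontinuous and below $\psi$, the function $\bar\psi$ is continuous on $\overline D$. We must show that $\bar t=t$.

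\emph{Step 1: contact points.} Given $y_0\in D$, write $y_0=\sum_{i\geq1}\theta_iy_i$ as a finite convex combination with $\theta_i>0$, $y_i\in\overline D$ and $\bar\psi(y_0)=\sum\theta_i\psi(y_i)$. Let $\ell$ be an affine function with slope $p$ supporting $\bar\psi$ at $y_0$. Then $\psi\geq\ell$, with equality at all $y_i$, $i\geq1$. Equivalently, for a constant $r>0$,
\[
t(y)^2+|y+p|^2\leq r^2\quad\text{on }\overline D,
\]
with equality at these points. Set $Z_i=(y_i+p)/r$ and $a_i=\Id-Z_i\otimes Z_i$.

If $y_i\in D$, then $\nabla\psi(y_i)=p$, and we put $\psi_i=\psi$. If $y_i\in\pa D$, then the ball $B_r(-p)$ contains $D$ and touches it at $y_i$. Hence $Z_i=\nu(y_i)$ and $a_i$ is the projection onto the tangent space. In this case we put $\psi_i=-r\,s_D-|y|^2/2$, where $s_D$ is the signed distance from $\pa D$, positive inside. Then $\psi_i=\psi$ on $\pa D$ and $\nabla\psi_i(y_i)=p$. In both cases $S_i=D^2\psi_i(y_i)$ is nonnegative on the range of $a_i$.

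Note that $p$ is unique. This is clear if $y_1\in D$. If $y_1\in\pa D$, the difference of two slopes is parallel to $\nu(y_1)$ and orthogonal to $y_1-y_0$, so it vanishes. Thus $\bar t$ is differentiable in $D$.

\emph{Step 2: choice of $y_0$.} Assume that $m=\max(\bar t-t)>0$. Fix $e\in\Gamma$ and, for small $\e>0$, let $y_0$ maximize $\bar t-t+\e\,e\cdot y$. Then $y_0$ lies in the compact set $\{\bar t-t\geq m/2\}\subset D$. By $W$-invariance $y_0\in\overline\Gamma$. On a wall $\alpha^\perp$ the derivative of $\bar t-t$ along $\alpha$ vanishes, while $\alpha\cdot e>0$. Hence $y_0\in\Gamma$.

The function $\tilde t=t-\e\,e\cdot y+\text{const}$ touches $\bar t$ from above at $y_0$, and $\tilde t(y_0)\geq t(y_0)+m/2$. We evaluate \eqref{eq:flat} on $\tilde t$. Since $\nabla\omega\cdot e\geq0$ and $\nabla\omega\cdot\nabla t$ is bounded on compact subsets of $D$, for $\e$ small we get
\begin{equation}\label{eq:contra}
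\G[\tilde t](y_0)\geq\lambda+c-C\e>\lambda .
\end{equation}
The function $\tilde\psi$ associated with $\tilde t$ touches $\bar\psi$ from below at $y_0$. Its gradient there is $p\in\overline\Gamma$. With $S_0=D^2\tilde\psi(y_0)$, $Z_0=(y_0+p)/r$ and $a_0=\Id-Z_0\otimes Z_0$, we have
\begin{equation}\label{eq:y0}
r\,\G[\tilde t](y_0)=d-1+\tr(a_0S_0)+F_p(y_0).
\end{equation}

\emph{Step 3: the equation at $y_i$, $i\geq1$.} Suppose that $\alpha\cdot p>0$. From $\ell(\sigma_\alpha y_i)\leq\psi(\sigma_\alpha y_i)=\ell(y_i)$ we get $\alpha\cdot y_i\geq0$. Equality is impossible, because $y_i+p$ equals $-t\nabla t$ or $r\nu$ and so is tangent to every wall through $y_i$. Thus $y_i\in\Gamma_p$.

We use \eqref{eq:flat} if $y_i\in D$, and (c) together with the constancy of the mean curvature if $y_i\in\pa D$. In both cases we obtain
\[
r\lambda=d-1+\tr(a_iS_i)+\sum_\alpha m_\alpha q_\alpha .
\]
Here $q_\alpha=c_\alpha(\alpha\cdot y_i)\,\alpha\cdot(y_i+p)$ if $\alpha\cdot y_i\neq0$. If $\alpha\cdot y_i=0$, then by continuity $q_\alpha=1+S_i\alpha\cdot\alpha/|\alpha|^2\geq1$. Therefore
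\begin{equation}\label{eq:yi}
r\lambda\geq d-1+\tr(a_iS_i)+F_p(y_i).
\end{equation}

\emph{Step 4: comparison of the second order terms.} Let $V$ be the span of the differences $y_i-y_0$. Take vectors $\zeta_i$ in the range of $a_i$, and $\zeta_0=\sum\theta_i\zeta_i+\sum\beta_iy_i$ with $\sum\beta_i=0$, all sums being over $i\geq1$. Let $y_i(\tau)$ be curves starting from $y_i$ with velocity $\zeta_i$, contained in $\pa D$ if $y_i\in\pa D$. The curve $y_0(\tau)=\sum(\theta_i+\tau\beta_i)y_i(\tau)$ has initial velocity $\zeta_0$, and
\[
(\tilde\psi-\ell)(y_0(\tau))\leq\sum(\theta_i+\tau\beta_i)(\psi_i-\ell)(y_i(\tau)).
\]
Expanding in $\tau$, we find
\begin{equation}\label{eq:second}
S_0\zeta_0\cdot\zeta_0\leq\sum\theta_i\,S_i\zeta_i\cdot\zeta_i\qquad\text{whenever }\ \zeta_0-\sum\theta_i\zeta_i\in V .
\end{equation}

Let $\Pi$ be the orthogonal projection onto $V^\perp$. Since $Z_i-Z_0\in V$, the matrices $\Pi a_i\Pi$ coincide for all $i\geq0$. Hence there are centered Gaussian vectors $\zeta_i$, $i\geq0$, with covariances $a_i$ and with the same projection $\Pi\zeta_i$: one samples the common projection first, and then each $\zeta_i$ from its conditional law. Taking expectations in \eqref{eq:second} gives
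\[
\tr(a_0S_0)\leq\sum\theta_i\tr(a_iS_i).
\]
Since $F_p$ is convex on $\Gamma_p$, \eqref{eq:y0} and \eqref{eq:yi} now yield $\G[\tilde t](y_0)\leq\lambda$. This contradicts \eqref{eq:contra}.
\end{proof}

\begin{cor}\label{cor:prop}
With the above notation, $c\leq r\leq C$ on $D$ and $\int_D|S|\,dy<\infty$. All principal curvatures of $\pa\Omega$ are at least $1/R$, and $\alpha\cdot\nu\geq\alpha\cdot y/R$ on $\pa D\cap\overline\Gamma$. Finally,
\begin{equation}\label{eq:kappa}
\kappa:=\frac{P(\Omega)}{|\Omega|}-\lambda=\frac1{|\Omega|}\int_{D\cap\Gamma}\frac{d\mu}r>0 .
\end{equation}
\end{cor}

\begin{proof}
The function $\Psi=-t^2/2$ satisfies $D^2\Psi\geq\Id$, vanishes on $\pa D$, and obeys $\Psi\geq-R\operatorname{dist}(\cdot,\pa D)$. Following the ray from $y$ in the direction $\nabla\Psi(y)$ up to $\pa D$, we get $|\nabla\Psi|\leq R$. This gives the upper bound on $r$ and, since $S\geq0$, the integrability of $S$. Uniform convexity gives $r^2=|\nabla\Psi|^2-2\Psi\geq-2\Psi(0)>0$.

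If $q$ is a limit value of $\nabla\Psi$ at $y\in\pa D$, then $q\cdot(z-y)+|z-y|^2/2\leq0$ for all $z\in\overline D$. So $q$ is a positive multiple of $\nu(y)$, and
\[
\nu(y)\cdot(y-z)\geq\frac{|y-z|^2}{2R}\qquad\text{for all }z\in\overline D .
\]
Letting $z\to y$ along $\pa D$ we bound the curvatures of $\pa D$. Taking $z=\sigma_\alpha y$ we bound $\alpha\cdot\nu$, and hence the other curvatures in (c). We also see that $Z$ extends continuously to the boundary, with $Z=\nu$. Since $\Div_\omega Z=\lambda+1/r$, the divergence theorem in $\Omega$ gives \eqref{eq:kappa}.
\end{proof}

In particular, convex bubbles are geodesically convex and are bounded by spheres.

\section{A first stability estimate}

Let $\mathcal H$ be the class of invariant functions whose restriction to $\Gamma$ depends only on $x'$, is $1$-Lipschitz, and is bounded by $1$ in absolute value. We write $\langle h\rangle_E$ for the mean value of $h$ on $E$.

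\begin{prop}\label{prop:transport}
Let $\Omega$ be a convex bubble. There is $c>0$ such that for every invariant set $E$ with $0<|E|<\infty$ and every $h\in\mathcal H$
\begin{equation}\label{eq:key}
\frac{P(E)}{|E|}\geq\frac{P(\Omega)}{|\Omega|}-\kappa\log\frac{|E|}{|\Omega|}+c\big(\langle h\rangle_E-\langle h\rangle_\Omega\big)^2 .
\end{equation}
\end{prop}

\begin{proof}
Intersecting $E$ with a geodesic ball does not increase its perimeter. Since $c$ will not depend on $E$, we may assume that $E$ is bounded. Let $\mu_E$ and $\mu_\Omega$ be the restrictions of $\mu$ to $E\cap\Gamma$ and $D\cap\Gamma$, normalized to have mass $1$. Set $\Lambda=\log(|\Omega|/|E|)$.

In Steps 1--3 we fix $\e\in(0,1)$, and the quantities \eqref{eq:defs} and $\G$ refer to the function $\sqrt{1+\e}\,t$. This replaces $\psi$ by $(1+\e)\psi+\e|y|^2/2$. Hence $S\geq\e\Id$, and $\nabla\psi$ is a diffeomorphism of $D$ onto a bounded open set.

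\emph{Step 1: the transported field.} By Brenier's theorem there are convex Lipschitz functions $\varphi,\phi$ on $\R^d$, with gradients in $\overline\Gamma$, such that $\nabla\varphi$ pushes $\mu_E$ to $(\nabla\psi)_\#\mu_\Omega$ and $\nabla\phi$ is its inverse almost everywhere. For $y\in D\cap\Gamma$ set
\[
x=\nabla\phi(\nabla\psi(y)),\qquad Y=x-y,\qquad B=D^2\varphi(x).
\]
Here and below, second derivatives of $\varphi$ and $\phi$ are understood pointwise, in the sense of Alexandrov. The map $y\mapsto x$ pushes $\mu_\Omega$ to $\mu_E$. By \cite[Section 4 and Appendix]{McC}, for a.e.\ $y$ we have $B>0$ and
\begin{equation}\label{eq:MA}
DY=B^{-1}S-\Id,\qquad\log\det(S^{-1}B)=\Lambda+\omega(x)-\omega(y).
\end{equation}

Consider the function
\[
\varrho(q)=\max_{y\in\overline D}\big(|y+q|^2+(1+\e)t(y)^2\big)^{1/2},\qquad q\in\R^d .
\]
It is convex, $1$-Lipschitz and $W$-invariant. For $q=\nabla\psi(y)$ the maximum is attained at $y$. Hence $\varrho$ is smooth near such a point $q$, with
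\[
\varrho=r,\qquad\nabla\varrho=Z,\qquad D^2\varrho=DZ\,S^{-1}=(S^{-1}+a)/r .
\]
Let $\varrho_j,\varphi_j$ be radial mollifications of $\varrho,\varphi$. The fields $\xi_j=\nabla\varrho_j\circ\nabla\varphi_j$ satisfy the assumptions of Lemma~\ref{lem:div}, and $\Div_\omega\xi_j\geq0$ on $\Gamma$. Fatou's lemma gives
\begin{equation}\label{eq:J}
\frac{P(E)}{|E|}\geq\int J\,d\mu_\Omega,\qquad J=\frac1r\Big(\tr(S^{-1}B)+\tr(aB)+\nabla\omega(x)\cdot(y+p)\Big)\geq0 .
\end{equation}

\emph{Step 2: a pointwise inequality.} The eigenvalues of $S^{-1}B$ are positive. By \eqref{eq:MA} and the concavity of $\omega$,
\[
\tr(S^{-1}B)\geq d+\log\det(S^{-1}B)\geq d+\Lambda+\nabla\omega(x)\cdot(x-y).
\]
Therefore $rJ\geq d+\Lambda+\tr(aB)+F_p(x)$. Set $T=aS/r=DZ-\Id/r$. Since $(B-S)B^{-1}(B-S)\geq0$ and $a\geq0$,
\[
\tr(aB)\geq2\tr(aS)-\tr(aSB^{-1}S)=\tr(aS)-r\tr(T\,DY).
\]
Differentiating $T_{ij}=\pa_jZ_i-\delta_{ij}/r$ and using \eqref{eq:flat}, we find
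\[
\Div_\omega(TY)=\tr(T\,DY)+Y\cdot\Big(\nabla\G-\frac1r\nabla F_p(y)\Big),
\]
where $\nabla F_p=D^2\omega\,(y+p)+\nabla\omega$ is computed with $p$ fixed. We combine these relations with \eqref{eq:breg}, noting that $r\leq C$ and $|h(x)-h(y)|\leq2\min\{1,|x'-y'|\}$. We obtain
\begin{equation}\label{eq:point}
J\geq\G+\frac{1+\Lambda}r+c\,|h(x)-h(y)|^2+\nabla\G\cdot Y-\Div_\omega(TY),
\end{equation}
with $c$ depending only on $\Omega$.

\emph{Step 3: the divergence term.} Let $\chi\in C_c^\infty(D)$ with $0\leq\chi\leq1$. We claim that
\begin{equation}\label{eq:parts}
\int\chi\Div_\omega(TY)\,d\mu_\Omega\leq-\int\nabla\chi\cdot TY\,d\mu_\Omega .
\end{equation}
Let $Y_j$ be defined as $Y$, with $\phi$ replaced by a mollification $\phi_j$. On a wall $\alpha^\perp$ the matrix $S$ commutes with $\sigma_\alpha$, and $a\alpha=\alpha$. Hence $T^{\mathsf T}\alpha$ is a nonnegative multiple of $\alpha$. Also $\alpha\cdot Y_j=\alpha\cdot\nabla\phi_j\geq0$ there. Thus $\alpha\cdot TY_j\geq0$ on the walls, and \eqref{eq:parts} holds for $Y_j$ by the divergence theorem.

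The only term of $\Div_\omega(TY_j)$ containing $D^2\phi_j$ is $\tr(aS\,D^2\phi_j\,S)/r$, which is nonnegative. On the support of $\chi$ the other terms are bounded by the $\mu_\Omega$-integrable function $C(1+|\nabla\omega|)$. So \eqref{eq:parts} follows from Fatou's lemma.

\emph{Step 4: conclusion.} Since $J\geq0$, we may multiply it by $\chi$ in \eqref{eq:J} and then use \eqref{eq:point} and \eqref{eq:parts}. By Jensen's inequality,
\[
\int\chi\,|h(x)-h(y)|^2d\mu_\Omega\geq\big(\langle h\rangle_E-\langle h\rangle_\Omega\big)^2-4\int(1-\chi)\,d\mu_\Omega .
\]
As $\e\to0$, the field $Y$ stays bounded and $\G\to\lambda$ in $C^1$ on the support of $\chi$. With all quantities now referring to $t$, we get
\[
\frac{P(E)}{|E|}\geq\int\chi\Big(\lambda+\frac{1+\Lambda}r\Big)d\mu_\Omega+c\big(\langle h\rangle_E-\langle h\rangle_\Omega\big)^2-C\int\big(1-\chi+|T^{\mathsf T}\nabla\chi|\big)\,d\mu_\Omega ,
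\]
where $C$ does not depend on $\chi$. Take $\chi=\eta(jt^2)$, with $\eta$ as in Lemma~\ref{lem:div}. Since $\nabla(t^2)=-2rZ$ and $aZ=t^2Z/r^2$,
\[
|T^{\mathsf T}\nabla\chi|=2j\,\eta'(jt^2)\frac{t^2}{r^2}|SZ|\leq C|S|\,\mathbf 1_{\{t^2\leq2/j\}} .
\]
By Corollary~\ref{cor:prop} this tends to zero in $L^1$ as $j\to\infty$. Now \eqref{eq:key} follows from \eqref{eq:kappa}.
\end{proof}

\section{Proof of Theorem \ref{thm:chamber}}

We need two more lemmas. The first deals with equality in a symmetrization. If $X=N\times M$ and $z\in N$, we write $E_z=\{m\in M:(z,m)\in E\}$.

\begin{lem}\label{lem:rigid}
Let $X=N\times M$, where $M$ is either the Euclidean factor or a rank one factor in which balls are the only isoperimetric sets. Let $\Omega$ be a convex bubble. If $|E_z|=|\Omega_z|$ for a.e.\ $z$ and $P(E)\leq P(\Omega)$, then $E=g\Omega$ for an isometry $g$ of $M$.
\end{lem}

\begin{proof}
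By Corollary~\ref{cor:prop}, the slices $\Omega_z$ are centered balls whose radius $\rho(z)$ is smooth and positive on a connected open set $U\subset N$. Up to a negligible set, $\pa\Omega$ lies over $U$. Set $\beta=(1+|\nabla\rho|^2)^{-1/2}$, and split the normal of $E$ as $(\nu^N,\nu^M)$. For $0\leq\chi\in C_c^\infty(U)$, the divergence theorem and slicing give
\[
\int_{\pa^*E}\chi\beta\big(|\nu^M|-\nabla\rho\cdot\nu^N\big)=\int_U\Big(\chi\beta\,P(E_z)-|E_z|\Div(\chi\beta\nabla\rho)\Big)dz .
\]
Since $P(E_z)\geq P(\Omega_z)$, the right hand side is at least its value for $\Omega$, which is $\int_{\pa\Omega}\chi$. The integrand on the left is at most $\chi$. Letting $\chi\uparrow1$, we see that equality holds throughout. So a.e.\ slice $E_z$ is a ball, with some center $m(z)$, and $\nu^N=-|\nu^M|\nabla\rho$ a.e.\ on $\pa^*E$.

It follows that for every bounded smooth function $u$ on $M$
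\begin{equation}\label{eq:slice}
\nabla_z\int_{E_z}u=\nabla\rho(z)\int_{\pa E_z}u\qquad\text{in }\mathcal D'(U).
\end{equation}
If $M$ is not flat, let $u$ be bounded and harmonic. If $M=\R^k$, let $u(m)=e^{i\xi\cdot m}$ with $|\xi|$ small. By the mean value property, the two integrals in \eqref{eq:slice} equal $u(m(z))V(\rho)$ and $u(m(z))V'(\rho)$, where $V$ is smooth and positive on the range of $\rho$. Hence $u(m(z))$ is a.e.\ constant. Countably many such functions separate the points of $M$, so $m(z)$ is a.e.\ constant.
\end{proof}

On the boundary $\Sigma$ of a convex bubble we consider the Jacobi operator and the second variation,
\[
\mathcal J=\Delta_\Sigma+|\II|^2+\Ric(\nu,\nu),\qquad Q(f)=\int_\Sigma|\nabla f|^2-\big(|\II|^2+\Ric(\nu,\nu)\big)f^2 .
\]

\begin{lem}\label{lem:unique}
A convex bubble $\Omega$ is the only perimeter minimizer among the invariant sets with its volume. Moreover, $Q(f)>0$ for every smooth invariant $f\not\equiv0$ with $\int_\Sigma f=0$.
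\end{lem}

\begin{proof}
Minimality follows from \eqref{eq:key}. If $E$ is another invariant minimizer, then $\langle h\rangle_E=\langle h\rangle_\Omega$ for all $h\in\mathcal H$. If $k=0$, this means that $E=\Omega$. If $k\geq1$, it means that $|E_z|=|\Omega_z|$ for a.e.\ $z\in X_0$. By Lemma~\ref{lem:rigid}, $E$ is then a translate of $\Omega$ in $\R^k$, and $E=\Omega$ by $O(k)$-invariance.

Apply \eqref{eq:key} to a smooth invariant volume preserving variation of $\Omega$ with initial normal velocity $f$. We get $Q(f)\geq c(\int_\Sigma fh)^2$ for all $h\in\mathcal H$. The fibers of the projection of $\Sigma$ to $X_0$ are orbits of $O(k)$. Hence $f$ is a uniform limit of multiples of functions in $\mathcal H$, and $\int_\Sigma fh\neq0$ for some $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chamber}]
Let $\mathcal V\subset(0,\infty)$ be the set of volumes of convex bubbles. By Lemma~\ref{lem:unique} and Corollary~\ref{cor:prop}, (i) and (ii) follow once we show that $\mathcal V=(0,\infty)$.

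\emph{$\mathcal V$ is not empty.} Under blow-up at $o$, the metric converges smoothly to the Euclidean one. The kernel of the Jacobi operator of the unit sphere consists of the linear functions, and no nonzero linear function is invariant. The implicit function theorem, applied to invariant functions, gives convex bubbles close to small geodesic balls.

\emph{$\mathcal V$ is open.} Consider the map $(f,\gamma)\mapsto(\mathcal Jf+\gamma,\int_\Sigma f)$, acting on invariant functions $f\in C^{2,\beta}(\Sigma)$ and constants $\gamma$. It is Fredholm of index zero, and it is injective by Lemma~\ref{lem:unique}. So every convex bubble belongs to a smooth family of invariant sets with constant mean curvature, parametrized by the volume. These sets are convex, since the curvatures of $\Sigma$ are positive.

\emph{$\mathcal V$ is closed.} Let $\Omega_j$ be convex bubbles with $|\Omega_j|\to v>0$. Comparison with geodesic balls bounds $P(\Omega_j)$. By \eqref{eq:kappa} the mean curvatures are bounded, and hence so are all the principal curvatures. By Blaschke's rolling theorem (or directly, if $d=1$), each trace $D_j$ contains a ball of fixed radius. By convexity and $W$-invariance, it contains the ball of that radius centered at $0$.

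Fix a ball $B'\subset\subset\Gamma$ inside the latter. If $y\in D_j\cap\overline\Gamma$, then $D_j$ contains $\frac12B'+[0,\frac12]y$. On this set $e^\omega\geq c$, so $|\Omega_j|\geq c|y|$. Thus the sets $\Omega_j$ are equibounded, and their boundaries are radial graphs bounded in $C^2$. By Schauder estimates, a subsequence converges smoothly to a convex bubble of volume $v$.

It remains to prove (iii). The family $\Omega_v$ is smooth, and $I'(v)=\lambda(v)>0$. Its normal velocity $f$ satisfies $-\mathcal Jf=\lambda'$ and $\int_\Sigma f=1$. So $f$ is $Q$-orthogonal to all functions with zero mean, in particular to $1/I(v)-f$. By Lemmas~\ref{lem:unique} and~\ref{lem:parallel},
\[
I''(v)=Q(f)\leq Q\big(1/I(v)\big)<0 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:prod}

Now $X$ is as in Theorem~\ref{thm:main}. We fix $v$ and write $\Omega=\Omega_v$ and $\Sigma=\pa\Omega$.

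\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: the isoperimetric sets.} Let $X=N\times M$, where $M$ is one of the factors. Schwarz symmetrization replaces each slice $E_z$ by the centered ball of $M$ with the same volume. Since balls are isoperimetric in $M$, it does not increase the perimeter \cite{Ros,MHH}. It also preserves invariance under isometries of $N$.

Symmetrizing a set $E$ of volume $v$ in all the factors, one after the other, we reach an invariant set. Hence $P(E)\geq P(\Omega)$. If equality holds, the last set is $\Omega$ by Theorem~\ref{thm:chamber}, and all the intermediate sets have the same perimeter. We apply Lemma~\ref{lem:rigid} to each symmetrization in reverse order, composing every time with the isometry just found. This gives $E=g\Omega$. In particular, $I$ is the isoperimetric profile of $X$.

\emph{Step 2: coercivity of the second variation.} For $e\in T_oX$, let $V_e$ be the Killing field generating the transvections along the geodesic with initial velocity $e$. Then $f_e=V_e\cdot\nu$ satisfies $\mathcal Jf_e=0$ and has zero mean. We claim that
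\begin{equation}\label{eq:coerc}
Q(f)\geq c\|f\|_{H^1}^2\qquad\text{if $f$ is $L^2$-orthogonal to $1$ and to all $f_e$.}
\end{equation}
By Step 1, $Q\geq0$ on functions with zero mean. If \eqref{eq:coerc} fails, then by compactness some $f\not\equiv0$ as in \eqref{eq:coerc} has $Q(f)=0$. Thus $\mathcal Jf$ is constant and $f$ is smooth.

Let $e\neq0$ be tangent to a single factor, and let $\sigma$ be the reflection of that factor in the hyperplane through $o$ orthogonal to $e$. By Corollary~\ref{cor:prop}, $f_e$ is positive on one of the two open halves into which the mirror divides $\Sigma$, and it vanishes on the mirror. So it spans the first Dirichlet eigenspace of $\mathcal J$ on that half. The function $f-f\circ\sigma$ is odd and lies in the kernel of $\mathcal J$, hence it is a multiple of $f_e$. It is also orthogonal to $f_e$, so it vanishes. Since these reflections generate $O(n_1)\times\dots\times O(n_l)\times O(k)$, the function $f$ is invariant. This contradicts Lemma~\ref{lem:unique}.

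\emph{Step 3: reduction to almost minimizers.} Set $L=1+I(v)/v$ and
\[
\mathcal F(F)=P(F)-I(v)+L\big||F|-v\big|,\qquad\mathcal A(F)=\inf_g|F\triangle g\Omega| .
\]
By \eqref{eq:kappa}, the function $w\mapsto I(w)/w$ is strictly decreasing and $L\geq\lambda+1$. Since $I$ is increasing, it follows that $\mathcal F(F)\geq\big||F|-v\big|$.

Let $E$ have volume $v$ and finite perimeter. We apply Ekeland's principle \cite{Eke} in the complete metric space of sets of finite volume, with distance $|E\triangle F|$. It gives a set $F$ such that $\mathcal F(F)+|E\triangle F|\leq\mathcal F(E)$ and
\begin{equation}\label{eq:almost}
P(F)\leq P(G)+(L+1)|F\triangle G|\qquad\text{for all }G .
\end{equation}
Then $\mathcal A(E)\leq\mathcal A(F)+\mathcal F(E)$, and in any case $\mathcal A(E)\leq2v$. It is therefore enough to prove that every sequence $F_j$ satisfying \eqref{eq:almost} and $\mathcal F(F_j)\to0$ has a subsequence along which $\mathcal A(F_j)^2\leq C\mathcal F(F_j)$.

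\emph{Step 4: conclusion.} Since $X$ is homogeneous, \eqref{eq:almost} yields uniform density estimates. So $F_j$ is covered by a bounded number of balls of fixed radius. Along a subsequence, $F_j$ splits into finitely many pieces with bounded diameters, diverging mutual distances, and volumes converging to numbers $v_i>0$. Then $\sum v_i=v$ and $\sum I(v_i)\leq I(v)$. As $I(w)/w$ is strictly decreasing, there is only one piece.

After applying isometries, a subsequence of $F_j$ is thus equibounded and converges in measure to an isoperimetric set. By Step 1 we may take this set to be $\Omega$. By the regularity theory for almost minimizers \cite{Tam,maggi}, for $j$ large $\pa F_j$ is the normal graph over $\Sigma$ of a function $f_j$, and $f_j\to0$ in $C^1$.

Move $F_j$ by the time one flow of $V_e$, with $e$ small, and take the $L^2$ products of the new graph function with the functions $f_{e'}$. As $j\to\infty$, the resulting maps of $e$ converge uniformly to the corresponding map for $\Omega$. The latter vanishes at $e=0$, and its differential there is the Gram matrix of the functions $f_e$, which is invertible. By a degree argument we may therefore assume that $f_j$ is orthogonal to all $f_e$.

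Taylor's formula gives
\[
P(F_j)-I(v)-\lambda(|F_j|-v)=\tfrac12Q(f_j)+o\big(\|f_j\|_{H^1}^2\big),\qquad
|F_j|-v=\int_\Sigma f_j+O\big(\|f_j\|_{L^2}^2\big).
\]
By \eqref{eq:coerc}, $Q(f_j)\geq c\|f_j\|_{H^1}^2-C(\int_\Sigma f_j)^2$. Since $L\geq\lambda+1$, for $j$ large we obtain
\[
\mathcal F(F_j)\geq c\|f_j\|_{H^1}^2+\big||F_j|-v\big|-C\big(|F_j|-v\big)^2\geq c\|f_j\|_{H^1}^2\geq c\,\mathcal A(F_j)^2 .
\]
This proves \eqref{eq:main}.
\end{proof}

The exponent in \eqref{eq:main} cannot be lowered. Indeed, consider a smooth volume preserving variation of $\Omega$, with parameter $\tau$, whose velocity $f\not\equiv0$ is orthogonal to all $f_e$. Its perimeter deficit is $O(\tau^2)$, while $\mathcal A\geq c|\tau|$.

\begin{oss}\label{rem:final}
The only property of the hyperbolic factors used in Step 1 is that they are rank one spaces in which balls are the only isoperimetric sets. According to \cite[Theorem 1.1]{Kal}, every rank one symmetric space of noncompact type has this property. With that result, the isoperimetric sets in any product of such spaces and a Euclidean space are exactly the sets $g\Omega_v$.
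\end{oss}

\begin{oss}
Theorem~\ref{thm:main} also yields an analogue of the theorem of \cite{cha} for a family of non-radial log-convex densities. On $\R^{n_1}\times\dots\times\R^{n_l}$ consider
\[
e^{w(x)}=\prod_{i=1}^l\Big(\frac{\sinh|x_i|}{|x_i|}\Big)^{n_i-1},
\]
which is the Jacobian of the exponential map of $\HH^{n_1}\times\dots\times\HH^{n_l}$ with curvatures $-1$. This map preserves radial lengths in each factor and strictly expands angular ones. So the weighted perimeter of $E$ is at least $P(\exp_oE)$, with equality exactly when $E$ is invariant. Therefore the convex set $\exp_o^{-1}\Omega_v$ is the only weighted isoperimetric set of weighted volume $v$.
\end{oss}

\begin{thebibliography}{99}

\bibitem{AFM} E. Acerbi, N. Fusco, M. Morini, \emph{Minimality via second variation for a nonlocal isoperimetric problem}, Comm. Math. Phys. 322 (2013), 515--557.

\bibitem{ALL} O. Alvarez, J.-M. Lasry, P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. 76 (1997), 265--288.

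\bibitem{BDS} V. B\"ogelein, F. Duzaar, C. Scheven, \emph{A sharp quantitative isoperimetric inequality in hyperbolic $n$-space}, Calc. Var. Partial Differential Equations 54 (2015), 3967--4017.

\bibitem{CRS} X. Cabr\'e, X. Ros-Oton, J. Serra, \emph{Sharp isoperimetric inequalities via the ABP method}, J. Eur. Math. Soc. 18 (2016), 2971--2998.

\bibitem{cha} G. R. Chambers, \emph{Proof of the log-convex density conjecture}, J. Eur. Math. Soc. 21 (2019), 2301--2332.

\bibitem{CL} M. Cicalese, G. P. Leonardi, \emph{A selection principle for the sharp quantitative isoperimetric inequality}, Arch. Ration. Mech. Anal. 206 (2012), 617--643.

\bibitem{CGPRS} E. Cinti, F. Glaudo, A. Pratelli, X. Ros-Oton, J. Serra, \emph{Sharp quantitative stability for isoperimetric inequalities with homogeneous weights}, Trans. Amer. Math. Soc. 375 (2022), 1509--1550.

\bibitem{DEN} R. F. de Lima, M. F. Elbert, B. Nelli, \emph{On stability and isoperimetry of constant mean curvature spheres of $\HH^n\times\R$ and $\mathbb S^n\times\R$}, arXiv:2301.11038.

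\bibitem{DMSV} G. De Philippis, A. R. M\'esz\'aros, F. Santambrogio, B. Velichkov, \emph{BV estimates in optimal transportation and applications}, Arch. Ration. Mech. Anal. 219 (2016), 829--860.

\bibitem{Eke} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974), 324--353.

\bibitem{FMP} A. Figalli, F. Maggi, A. Pratelli, \emph{A mass transportation approach to quantitative isoperimetric inequalities}, Invent. Math. 182 (2010), 167--211.

\bibitem{FL} N. Fusco, D. A. La Manna, \emph{Some weighted isoperimetric inequalities in quantitative form}, arXiv:2207.06250.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Hel} S. Helgason, \emph{Groups and Geometric Analysis}, Academic Press, 1984.

\bibitem{HH} W.-T. Hsiang, W.-Y. Hsiang, \emph{On the uniqueness of isoperimetric solutions and imbedded soap bubbles in non-compact symmetric spaces, I}, Invent. Math. 98 (1989), 39--58.

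\bibitem{Hs} W.-Y. Hsiang, \emph{On soap bubbles and isoperimetric regions in non-compact symmetric spaces, I}, T\^ohoku Math. J. 44 (1992), 151--175.

\bibitem{Kal} D. Kalaj, \emph{The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type}, arXiv:2607.20055.

\bibitem{Kor} N. Korevaar, \emph{An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}, Proc. Sympos. Pure Math. 45, Part 2 (1986), 81--89.

\bibitem{maggi} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{McC} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997), 153--179.

\bibitem{MHH} F. Morgan, S. Howe, N. Harman, \emph{Steiner and Schwarz symmetrization in warped products and fiber bundles with density}, Rev. Mat. Iberoam. 27 (2011), 909--918.

\bibitem{Ros} A. Ros, \emph{The isoperimetric problem}, in: Global Theory of Minimal Surfaces, Clay Math. Proc. 2 (2005), 175--209.

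\bibitem{Tam} I. Tamanini, \emph{Regularity Results for Almost Minimal Oriented Hypersurfaces in $\R^n$}, Quaderni del Dipartimento di Matematica dell'Universit\`a di Lecce, 1984.

\end{thebibliography}

\end{document}
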